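\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\Circ}{\operatorname{Circ}}

\title{Exceptional times for the critical FK-Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The FK-Ising model is the random-cluster model with cluster weight $q=2$. At its critical point on $\ZZ^2$ it has no infinite cluster. We let the model evolve under its stationary heat-bath dynamics and prove that, almost surely, there are \emph{exceptional times} at which an infinite cluster is present. These times form a set of Hausdorff dimension at least $1-8/(3\pi)$. For independent percolation ($q=1$), exceptional times were found by Schramm--Steif and Garban--Pete--Schramm. Their existence for $q=2$ was predicted by Duminil-Copin--Garban--Pete.
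\end{abstract}

\section{Introduction}

The critical FK-Ising measure $\phi_U$ on a finite subgraph $U$ of $\ZZ^2$, with free boundary conditions, gives a set $\omega$ of open edges a probability proportional to $(\sqrt2)^{|\omega|}2^{k(\omega)}$, where $k(\omega)$ is the number of clusters. Its connection probabilities are the spin correlations of the critical Ising model. Its interfaces converge to $\mathrm{SLE}_{16/3}$ \cite{Smi,CDHKS} and its cluster boundaries to $\mathrm{CLE}_{16/3}$ \cite{KS2}. As $U$ increases to $\ZZ^2$, the measures converge to a limit $\phi$ under which all clusters are finite.

In the \emph{heat-bath dynamics}, each edge is updated at the times of a rate one Poisson process. It becomes open with probability $\sqrt2/(1+\sqrt2)$ if its endpoints are joined by a path of other open edges, and with probability $1/(1+\sqrt2)$ otherwise. Run the stationary dynamics in every box $\Lambda_n=[-n,n]^2\cap\ZZ^2$, using the same clocks and the same uniform variables for the updates. These processes increase with $n$. Their limit $(\omega_t)_{t\in\mathbb R}$ obeys the update rule and has marginal $\phi$; it is the stationary dynamics on $\ZZ^2$ (see \cite[Chapter 8]{Gri}). Call $t$ \emph{exceptional} if $\omega_t$ has an infinite cluster. A fixed time is a.s. not exceptional.

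\begin{theorem}\label{main}
The heat-bath dynamics of the critical FK-Ising model on $\ZZ^2$ a.s. has exceptional times. The Hausdorff dimension of the set of these times is a.s. constant, and is at least
\begin{equation}
1-\frac{8}{3\pi}=0.151\ldots
\end{equation}
\end{theorem}

Dynamical percolation, which is the case $q=1$, was introduced by H\"aggstr\"om, Peres and Steif \cite{HPS}. Schramm and Steif \cite{SS} found exceptional times on the triangular lattice. Garban, Pete and Schramm \cite{GPS} showed that their dimension is $31/36$, and that they also exist on $\ZZ^2$. Duminil-Copin, Garban and Pete \cite{DGP} predicted exceptional times for the random-cluster model with $1\le q<q^*\approx3.83$. For $q=2$ the predicted dimension is $10/13$. Theorem~\ref{main} settles existence for $q=2$; it does not determine the dimension.

The proofs in \cite{SS,GPS}, and their extension to long-range exclusion dynamics \cite{GV}, derive quantitative noise sensitivity from Fourier analysis on a product space. Tassion and Vanneuville replaced the Fourier analysis by differential inequalities \cite{TV1}, and used these to prove noise sensitivity of crossings for the Ising model at high temperature \cite{TV2}. The critical FK-Ising model has polynomially decaying correlations and a nonlocal update rule, and is not covered by these methods.

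Our proof does not use noise sensitivity. We follow the strategy by which Miller, Sun and Wilson \cite{MSW} found the dimension of the CLE gasket, a form of the multi-scale second moment method of \cite{DPRZ}: we require loops that renew the model at a sequence of scales, so that only one annulus has to be understood. Within an annulus, we turn a typical configuration into one with a crossing by opening a few edges. The edges are chosen by a lattice version of the uniform CLE exploration of Werner and Wu \cite{WW}. The choice costs entropy at most $4/(3\pi)$ per unit of logarithmic scale, while at scale $r$ each edge is spread over at least $r^{1/2-o(1)}$ positions. The theorem holds because $4/(3\pi)<1/2$.

\subsection*{Outline}
Section~\ref{sprelim} gathers facts about the model and its scaling limit, and computes one constant from the $\mathrm{SLE}_\kappa(\kappa-6)$ diffusion. Section~\ref{sproofs} contains the proof of Theorem~\ref{main}.

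\section{Preliminaries}\label{sprelim}

\subsection{The dynamics in finite volume}

Let $P_t=P^U_t$ be the heat-bath semigroup on $L^2(\phi_U)$. It is reversible, with Dirichlet form $\cE(g)\asymp\sum_b\phi_U[(\nabla_bg)^2]$, where $\nabla_bg$ is the change in $g$ when the edge $b$ is flipped. By the spectral theorem,
\begin{equation}\label{spectral}
\cE(P_tg)\le\|g\|^2/t,\qquad \|g-P_tg\|^2\le t\,\cE(g),\qquad \EE[(g(\omega_t)-g(\omega_0))^2]\le2t\,\cE(g).
\end{equation}

We use the following monotonicity properties freely \cite{Gri}. If $U\subset U'$, then under $\phi_{U'}$ the conditional law of the edges of $U$, given the other edges, dominates $\phi_U$. The semigroup preserves increasing functions. Holding some edges closed lowers the process, and holding them open raises it. For all these processes the law at time $t$ from a fixed initial state is positively associated, by Harris' theorem \cite{Har}. Hence, for increasing events $A_i$ depending on subgraphs $U_i\subset U$,
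\begin{equation}\label{harris}
P^U_t\one_{\bigcap_iA_i}(\omega)\ge\prod_iP^{U_i}_t\one_{A_i}(\omega|_{U_i}).
\end{equation}

\subsection{Crossing estimates}

We need the theorem of Chelkak, Duminil-Copin and Hongler \cite[Theorem 1.1]{CDH}: if the discrete extremal length of a topological rectangle is bounded above and below, then its crossing probability is bounded away from $0$ and $1$, uniformly in the boundary conditions. We refer to this as RSW. We also use that the one-arm probability at scale $n$ is of order $n^{-1/8}$ \cite{DHN}.

A \emph{domain} is a finite connected set $V\subset\ZZ^2$ that contains $0$ and has connected complement. We identify it with its induced graph. Let $\partial V$ be the set of edges with exactly one endpoint in $V$. For $e\in\partial V$, let $x_e$ be that endpoint and $K_e$ its cluster. A cluster \emph{surrounds} $0$ if it contains $0$ or an open circuit around $0$.

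The closed unit squares $S_v$ centered at the points $v\in V$ tile a Jordan domain $\Omega$, bounded by the dual edges $e^*$, $e\in\partial V$. Let $\psi:\Omega\to\DD$ be conformal with $\psi(0)=0$ and $\psi'(0)>0$. Write $\rho(V)=1/\psi'(0)$ for the conformal radius, $h(e)=h_V(e)$ for the harmonic measure of $e^*$ from $0$, and $\zeta_e$ for the image of the midpoint of $e^*$. We set $h_V(e)=0$ for $e\notin\partial V$. For $0\le s\le t\le1/2$, define
\[
B_e(s)=\{v\in V:\operatorname{dist}(\zeta_e,\psi(S_v))\le s\},\qquad a_e(s,t)=\phi_V[B_e(s)\lra V\setminus B_e(t)].
\]

Assume that $\rho(V)$ is large. A crosscut separating $e^*$ from $0$ has diameter at least $1/2$, so the length--area principle gives
\begin{equation}\label{squares}
\sup_{S_v}|\psi-\zeta_e|\le C\max\Bigl\{h(e),\inf_{S_v}|\psi-\zeta_e|\Bigr\}.
\end{equation}
Since $\Omega$ has only finitely many local shapes, we also have $h(e)\asymp1-|\psi(x_e)|\asymp|\psi(x_e)-\zeta_e|$, and $|\zeta_e-\zeta_f|\ge c\,h(e)$ for $f\ne e$. For the same reason, $\psi^{-1}((1-s)\zeta_e)$ is at distance at least $c$ from $\partial\Omega$ when $s\ge h(e)$.

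\begin{lemma}\label{rsw}
The following hold uniformly in $V$, $e\in\partial V$ and $0\le s\le t\le u\le1/2$.
\begin{enumerate}
\item[(i)] $a_e(s,t)a_e(t,u)\asymp a_e(s,u)$ and $a_e(0,h(e))\asymp1$. If $s\ge h(e)$, then $c(s/t)^C\le a_e(s,t)\le C(s/t)^c$.
\item[(ii)] Conditioning the edges inside $B_e(s)$ and outside $B_e(t)$ to be open increases $a_e(s,t)$ by at most a constant factor.
\item[(iii)] $\phi_V[K_e\text{ surrounds }0]\asymp\rho(V)^{1/8}\phi_V[x_e\lra0]\asymp a_e(0,1/2)$.
\item[(iv)] If $s\ge h(e)$, the event $F$ depends on the edges of $B_e(s)$, and $B_e(t)\subset V'\subset V$, then $\phi_{V'}[F]=(1+O((s/t)^c))\,\phi_V[F]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a large constant $\lambda$ and $s\ge h(e)$. By \eqref{squares} and the comparability of discrete and continuous extremal lengths \cite[Section 6]{Che}, RSW applies to the half-annulus $B_e(\lambda s)\setminus B_e(s)$, in both directions and for both open and dual paths. This gives the upper bound $C(s/t)^c$. Gluing crossings by FKG gives the lower bounds on the connection probabilities in (i) and (iii). Here $x_e$ is joined to an open crosscut at scale $h(e)$ by opening a path of bounded length.

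For (ii), the crossing contains a crossing from scale $\lambda s$ to scale $t/\lambda$. Given the latter, the two remaining half-annuli contain dual crosscuts with probability at least $c$, and between such crosscuts the measure is dominated by $\phi_V$. The remaining upper bounds in (i) and (iii) follow from (ii).

For (iv), let $F'$ be the decreasing event that the edges of $V$ not in $V'$ are closed. Then $\phi_{V'}[F]/\phi_V[F]=\phi_V[F'\mid F]/\phi_V[F']$. Both probabilities on the right lie between the values obtained by conditioning $B_e(s)$ to be all open and all closed. The ratio of these two values is at least the probability, under the first conditioning, of a dual crosscut between scales $s$ and $t$.
\end{proof}

\subsection{Scaling limits}

A \emph{Dobrushin domain} is a simply connected lattice domain whose boundary consists of a wired arc and a free arc.

\begin{proposition}\label{limits}
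Fix $M$ and let $r\to\infty$. Consider Dobrushin domains in $\Lambda_{Mr}$ with conformal radius $\rho\ge r/M$ from $0$, in which the harmonic measure of the wired arc tends to $\theta/2\pi\in(0,1)$.
\begin{enumerate}
\item[(a)] \textup{\cite{Smi,CDHKS,KS1}} The image of the interface in $\DD$ converges in law, as a curve, to chordal $\mathrm{SLE}_{16/3}$.
\item[(b)] \textup{\cite{CHI1,CHI2}} $\rho^{1/8}\,\PP[0\lra\text{wired arc}]\to C_0\sin^{1/2}(\theta/4)$ for a constant $C_0>0$.
\item[(c)] \textup{\cite{KS2,GW,SSW}} The rescaled loops of $\phi_{\Lambda_r}$ converge to nested $\mathrm{CLE}_{16/3}$. For the successive CLE loops around $0$, the decrements of the logarithm of the conformal radius are i.i.d. with mean $3\pi$.
\end{enumerate}
\end{proposition}

By compactness, (a) and (b) are uniform for $\theta$ in compact subsets of $(0,2\pi)$. By the Beurling estimate, the choice of polygon representing a lattice domain does not matter.

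Let $N$ be the number of clusters that surround $0$ and avoid $\Lambda_r$. Each contributes two loops around $\Lambda_{r-1}$. Under $\phi_{\Lambda_{Mr}}$ the variable $N$ has exponential tails uniformly in $r$, by RSW. So (c) and the renewal theorem give
\begin{equation}\label{nesting}
\limsup_{r\to\infty}\phi_{\Lambda_{Mr}}[N]\le\Bigl(\frac1{6\pi}+o(1)\Bigr)\log M\qquad(M\to\infty).
\end{equation}

\subsection{Diffusion estimate}

Let $\kappa=16/3$. Under $\mathbf P_\theta$, let $\gamma$ be a chordal $\mathrm{SLE}_\kappa$ in $\DD$ from $e^{i\theta}$ to $1$, and call the arc $\{e^{iy}:0<y<\theta\}$ wired. Until it separates $0$ from $1$, the curve is a radial $\mathrm{SLE}_\kappa(\kappa-6)$ \cite{SW}; see also \cite[Section 2.1]{MSW}. Write $e^{iW_t}$ for the driving function and $e^{iO_t}$ for the force point, with $O_0=0$, and put $\theta_t=W_t-O_t$. Then
\[
d\theta_t=\sqrt\kappa\,dB_t+\tfrac23\cot(\theta_t/2)\,dt,\qquad dO_t=-\cot(\theta_t/2)\,dt.
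\]
Let $\sigma$ be the exit time of $\theta_t$ from $(0,2\pi)$. The origin is on the wired side of $\gamma$ exactly when $\theta_\sigma=2\pi$. This has probability
\[
S(\theta)=S_0^{-1}\int_0^\theta\sin^{-1/2}(y/2)\,dy,
\]
where $S_0$ is chosen so that $S(2\pi)=1$. The Green function of the stopped diffusion is
\begin{equation}\label{green}
\mathsf G(\theta,y)=\tfrac38S_0\,S(\theta\wedge y)\bigl(1-S(\theta\vee y)\bigr)\sin^{1/2}(y/2).
\end{equation}

Let $D$ be the component of $0$ in $\DD\setminus\gamma$ if $\theta_\sigma=0$, and let $D=\varnothing$ otherwise. Let $H$ be the probability that Brownian motion from $0$ leaves $D$ before reaching $\partial\DD$, so that $H=1$ when $D=\varnothing$.

As $\theta\to0$, the measures $\mathbf P_\theta/S(\theta)$ converge, on the sets where $\DD\setminus D$ has diameter bounded below, to the \emph{bubble measure} $\mu$ given by the It\^o excursions of $\theta_t$ from $0$. Indeed, by \eqref{green}, the integral of $\cot(\theta_t/2)$ until $\theta_t$ leaves $(0,\theta_1)$ has mean $O(S(\theta)\theta_1^{1/2})$. So the hull grown up to that time is negligible for small $\theta_1$, and the strong Markov property applies. Note that $\mu[D=\varnothing]=1$.

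\begin{proposition}\label{four}
$\mu[H]=4$.
\end{proposition}

\begin{proof}
On $\{\theta_\sigma=0\}$, let $g:D\to\DD$ be conformal with $g(0)=0$ and $g'(0)>0$. For $\gamma(t)\in\partial D$, lift the argument of $g(\gamma(t))$ by adding the continuous branch of $\arg\gamma(t)$ that starts at $\theta$ to the branch of $\arg(g(z)/z)$ that vanishes at $0$. Let $X_0$ and $X_1$ be its values when $\gamma$ starts and finishes tracing $\partial D$. Then $2\pi H=X_0-X_1$ and $X_1=W_\sigma=O_\sigma$.

On this event $\arg\gamma$ ends at $0$. Reversing $\gamma$ and reflecting it in the line of angle $\theta/2$ preserves its law \cite{MS}, and sends $(X_0,X_1)$ to $(\theta-X_1,\theta-X_0)$. Therefore
\begin{align*}
2\pi\,\mathbf E_\theta[H;\theta_\sigma=0]&=O(\theta)-2\,\mathbf E_\theta[O_\sigma;\theta_\sigma=0]\\
&=O(\theta)+2\int_0^{2\pi}\mathsf G(\theta,y)\cot(y/2)(1-S(y))\,dy.
\end{align*}
Divide by $S(\theta)\asymp\theta^{1/2}$ and let $\theta\to0$. Small hulls are negligible, by the bound preceding the proposition. An integration by parts and the symmetry $S(2\pi-y)=1-S(y)$ give
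\[
\mu[H;D\ne\varnothing]=\frac{3S_0}{2\pi}\int_0^{2\pi}(1-S(y))^2\,d\bigl(\sin^{1/2}(y/2)\bigr)=\frac3\pi\int_0^{2\pi}(1-S(y))\,dy=3.\qedhere
\]
\end{proof}

\section{Proofs}\label{sproofs}

The second moment estimate is Lemma~\ref{second}. In Section~\ref{sscircuits} we derive it, by renewal at open circuits, from a bound for a single annulus, Proposition~\ref{annulus}. Section~\ref{ssannulus} reduces that bound to a statement about the static model, which is proved in Sections~\ref{sschain} and~\ref{ssrates}. Section~\ref{ssdim} deduces Theorem~\ref{main}. Throughout, $\xi_0=4/(3\pi)$.

\subsection{Circuits at a sequence of scales}\label{sscircuits}

Let $\Circ(R)$ be the event that $\Lambda_{2R}\setminus\Lambda_R$ contains an open circuit around $0$, and put
\[
A(r,R)=\Circ(R)\cap\{\Lambda_r\lra\partial\Lambda_{2R}\}.
\]

\begin{lemma}\label{second}
For each $a\in(2\xi_0,1)$ there are $C$ and $R_1$ with the following property. For every $n$ there are a box $\Lambda$ and a function $F\ge0$ of the edges of $\Lambda$, vanishing unless $\Lambda_{2R_1}\lra\partial\Lambda_n$, such that
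\[
\phi_\Lambda[F]\ge1/2,\qquad\phi_\Lambda[F\,P_tF]\le Ct^{-a}\quad(0<t\le1).
\]
\end{lemma}

The input is the following bound on the chance that the dynamics produces a crossing in a short time, starting from a typical configuration.

\begin{proposition}\label{annulus}
Let $\xi>\xi_0$ and $0<\delta<1/2$. There is $C$ such that for all large $r$, all $R\ge2r$ and every box $\Lambda\supset\Lambda_{8R}$,
\[
\phi_\Lambda\bigl[P_{r^{-\delta}}\one_{A(r,R)}<(r/R)^\xi\bigr]\le\frac{C}{\log(R/r)}.
\]
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{second}, given Proposition~\ref{annulus}]
Choose $\xi>\xi_0$, $\delta<1/2$ and $\chi>1$ with $\chi\xi/\delta=a$. Put $R_{k+1}=\lceil R_k^\chi\rceil$ and $t_k=R_k^{-\delta}$. Take $m$ with $R_{m+1}\ge n$, and let $\Lambda=\Lambda_{8R_{m+1}}$.

On $\Circ(R_k)$, let $\Gamma_k$ be the innermost open circuit of that annulus. Let $Q_k$ be the kernel that runs the dynamics for time $t_k$ on the edges strictly outside $\Gamma_k$. It does not change $\Gamma_k$, so it is reversible for $\phi_\Lambda$ restricted to $\Circ(R_k)$, and its Dirichlet form is at most $\cE$. Since $\Gamma_k$ is open, the exterior evolves as if every edge inside $\Gamma_k$ were open.

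Sample $\varpi_0$ from $\phi_\Lambda[\,\cdot\mid\Circ(R_1)]$. Given $\varpi_{k-1}$, sample $\varpi_k$ from $Q_k(\varpi_{k-1},\cdot)$ conditioned on
\[
\Circ(R_{k+1})\cap\{\Gamma_k\lra\partial\Lambda_{2R_{k+1}}\},
\]
and let $q_k$ be the probability of this event under $Q_k(\varpi_{k-1},\cdot)$. In $\varpi_m$ the circuits $\Gamma_1,\dots,\Gamma_{m+1}$ are all connected.

Let $\bar\varpi_{k-1}$ be $\varpi_{k-1}$ with the inside of $\Gamma_k$ opened. We claim that its law dominates $\phi_\Lambda$. For $k=1$ this is FKG. For the inductive step, compare with $P_{t_k}$, which preserves $\phi_\Lambda$ and the stochastic order. Holding edges open, conditioning a positively associated law on an increasing event, and opening more edges all raise the law. This proves the claim.

We also have $q_k\ge P_{t_k}\one_{A(R_k,R_{k+1})}(\bar\varpi_{k-1})$, and the right side is increasing in $\bar\varpi_{k-1}$. Call the sequence \emph{perfect} if $q_k\ge(R_k/R_{k+1})^\xi$ for all $k\le m$. By Proposition~\ref{annulus}, this fails with probability at most $\sum_kC/\log R_k$, which is less than $1/2$ for large $R_1$.

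Let $F_k$ be the density, with respect to $\phi_\Lambda$, of the law of $\varpi_k$ restricted to perfect sequences. By induction, $F_k\le CR_{k+1}^\xi$, and the restricted law of $(\varpi_{k-1},\varpi_k)$ is at most $CR_{k+1}^\xi\,\phi_\Lambda\otimes Q_k$. Hence $\|F_k-F_{k-1}\|^2\le CR_{k+1}^\xi$. By Cauchy--Schwarz and \eqref{spectral},
\[
\phi_\Lambda[(F_k-F_{k-1})g]^2\le CR_{k+1}^\xi\,t_k\,\cE(g)\qquad\text{for all }g.
\]
Apply this to $g=P_{t/2}g'$ with $\|g'\|=1$, and use \eqref{spectral} again. Since $R_{k+1}^\xi\asymp t_k^{-a}$ and $a<1$,
\[
\|P_{t/2}F_m\|\le C+C\sum_kt_k^{-a/2}\min\{1,t_k/t\}^{1/2}\le Ct^{-a/2}.
\]
So $F=F_m$ has the required properties.
\end{proof}

\subsection{Probability of crossing an annulus}\label{ssannulus}

Fix a small $\eps>0$ and a large power of two $M$. Limits are taken as $r\to\infty$ unless stated otherwise. Constants may depend on $\eps$, but not on $r$ or $M$. We consider a rectangle $Q$, a subgraph $U$ and a part $I$ of $\partial Q$, in two cases:
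\begin{enumerate}
\item[(I)] $U=Q=[-13r,2r]\times[-2r,2r]$, and $I$ is the left side.
\item[(II)] $Q=\Lambda_{Mr}$, $U$ is $Q$ with the edges of $\Lambda_{r/M^2}$ deleted, and $I=\partial Q$.
\end{enumerate}

\begin{proposition}\label{transport}
In both cases one can couple $\omega\sim\phi_U$ with a configuration $\omega'$, a random variable $Y\ge0$ and an event $G$ so that the following hold.
\begin{enumerate}
\item[(a)] $\limsup\PP[G^c]\le C/\log M$, and on $G$ the configuration $\omega'$ connects $\Lambda_r$ to $I$.
\item[(b)] $\EE[F(\omega')e^{-Y};G]\le C\phi_U[F]$ for all $F\ge0$.
\item[(c)] If $\cE(g_r)\le r^{1/2-3\eps}$, then $(g_r(\omega')-g_r(\omega))\one_G\to0$ in probability.
\item[(d)] $\limsup\EE[Y;G]$ is finite. In case \textup{(II)} it is at most $e^{2\eps}\xi_0\log M$, and $Y\le(\log M)^2$ on $G$.
\end{enumerate}
\end{proposition}

We prove this in Section~\ref{sschain}, after drawing the consequence we need.

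\begin{proof}[Proof of Proposition~\ref{annulus}]
Take $\eps$ so small that $\delta+4\eps<1/2$ and $e^{4\eps}\xi_0<\xi$.

\emph{Step 1: From the coupling to the semigroup.} In either case, let $A\supset\{\Lambda_r\lra I\}$ be an increasing event. For $t'<t$ we have
\[
\|P_{t'}\one_A-P_t\one_A\|^2\le\|P_{t'}\one_A\|^2-\|P_t\one_A\|^2.
\]
So among the times $r^{-\delta}(\log r)^{-j}$, $0\le j\le\sqrt{\log r}$, there are two consecutive ones $t'_r<t_r$ with $\|P_{t'_r}\one_A-P_{t_r}\one_A\|\to0$. Put $u=P_{t_r}\one_A$. Then $\cE(u)\le1/t_r\le r^{\delta+\eps}$.

Fix $s>0$ and a Lipschitz function $\upsilon$ with $\one_{[0,2s]}\le\upsilon\le\one_{[0,3s]}$ on $[0,1]$. By \eqref{spectral}, $\|\upsilon(u)-P_{t'_r}\upsilon(u)\|^2=O(t'_r/t_r)\to0$. Thus
\[
\phi_U[A,\ u\le2s]\le\phi_U[\upsilon(u)P_{t'_r}\one_A]+o(1)=\phi_U[\upsilon(u)u]+o(1)\le3s+o(1).
\]
Parts (a)--(c) of Proposition~\ref{transport} now give, for fixed $y$ and $s$,
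\begin{equation}\label{lower}
\limsup\PP[G,\ Y\le y,\ u(\omega)\le s]\le Cse^y.
\end{equation}

\emph{Step 2: A moment bound.} Let $E(n)=\Circ(n)\cap\{\Lambda_n\lra\partial\Lambda_{4n}\}$ and $U_n=\Lambda_{8n}\setminus\Lambda_{n/2}$. We claim that for every $\delta<1/2$ and all large $n$,
\begin{equation}\label{moment}
\phi_{U_n}\bigl[(\log P^{U_n}_t\one_{E(n)})^2\bigr]\le C\qquad(t\ge n^{-\delta}).
\end{equation}

Apply Step 1 in case (I), with an exponent $\delta'\in(\delta,1/2)$ and a correspondingly small $\eps$. Let $A$ be the horizontal crossing of $[-13r,-r]\times[-2r,2r]$. Given $\eta>0$, choose $M$, then $y$, then $s$, to get $\phi_Q[u\ge s]\ge1-\eta$ for large $r$. For $t\ge r^{-\delta'}$ we have $P_t\one_A\ge sP_{t-t_r}\one_{\{u\ge s\}}$. By Markov's inequality, the increasing event $\{P^Q_t\one_A\ge s/2\}$ has probability at least $1-2\eta$.

Call a translated or rotated copy of $Q$ in $U_n$ \emph{favorable} if this event occurs in it. This has conditional probability at least $1-2\eta$ given all edges outside the copy. Take $r=\lfloor n/k\rfloor$ with $k\le n^{c}$, where $c$ is small enough that $r^{-\delta'}\le n^{-\delta}$. For small $\eta$, the Peierls argument on a grid of mesh $4r$ shows the following. With probability at least $1-Ce^{-ck}$, there are at most $Ck^2$ favorable copies whose crossing events together imply $E(n)$. In that case $-\log P_t\one_{E(n)}\le Ck^2$, by \eqref{harris}. We also always have $-\log P_t\one_{E(n)}\le Cn^2\log n$, by forcing every edge open. These bounds prove \eqref{moment}.

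\emph{Step 3: The mean at ratio $M$.} Apply Step 1 in case (II), with $A=\{\Lambda_r\lra\partial\Lambda_{Mr/2}\}$. This event contains $E(r)\cap E(2r)\cap\dots\cap E(Mr/8)$. So $\|\log u\|\le C\log M$, by \eqref{harris} and by \eqref{moment} with exponent $\delta+\eps$.

Sum \eqref{lower} over the integers $y\le(\log M)^2+1$, with $s=e^{-y}(\log M)^{-3}$. Outside an event of probability at most $C/\log M$, the event $G$ occurs and $-\log u(\omega)\le Y+1+3\log\log M$. By Cauchy--Schwarz, for large $r$,
\[
\phi_U[-\log u]\le e^{2\eps}\xi_0\log M+C\sqrt{\log M}.
\]
The functions $-\log$ and $\log^2$ are convex on $(0,1]$. By Jensen's inequality, this bound and the bound on $\|\log u\|$ therefore hold for $P_t\one_A$ at all times $t\ge r^{-\delta}$.

\emph{Step 4: Many annuli.} Let $t=r^{-\delta}$ and $r_j=(M/4)^jr$, and let $J$ be the last index with $r_J\le R$. Put
\[
A_j=\{\Lambda_{r_j}\lra\partial\Lambda_{2r_{j+1}}\}\cap E(r_{j+1}),\qquad W_j=\Lambda_{2Mr_j}\setminus\Lambda_{r_j/(2M^2)},\qquad X_j=-\log P_t^{W_j}\one_{A_j}.
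\]
By Steps 2 and 3, we can fix $M$ so that, under $\phi_{W_j}$, the variable $X_j$ has mean at most $e^{3\eps}\xi_0\log(M/4)$ and bounded variance.

The event $A(r,R)$ contains the intersection of $A_0,\dots,A_{J-1}$ and $O(\log M)$ events $E(n)$ with $r_J\le n\le R$. So $-\log P_t\one_{A(r,R)}$ is at most $\sum_{j<J}X_j$ plus a term bounded in $L^2$. Each $X_j$ is a decreasing function of the edges of $W_j$, and the annuli $W_j$ in one residue class modulo $4$ are disjoint. The $X_j$ in one class are therefore dominated by independent variables having their laws under $\phi_{W_j}$. Chebyshev's inequality for each class finishes the proof.
\end{proof}

\subsection{Opening a chain of clusters}\label{sschain}

For a domain $V$ and a cluster $K=K_e$, let $V[K]$ be the component of $0$ in $V\setminus K$, taken to be empty if $0\in K$. When nonempty it is a domain, and given $K$ its edges have law $\phi_{V[K]}$. This is the lattice form of the renewal of CLE inside clockwise loops \cite[Proposition 2.3]{MSW}. Put
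\[
H(V,K)=1-\sum_{e\in\partial V}h_{V[K]}(e),\qquad m_V(e)=C_1\,\rho(V)^{1/8}\phi_V[x_e\lra0],
\]
where $C_1$ is defined by $C_1C_0\sin^{1/2}(\theta/4)\sim S(\theta)$ as $\theta\to0$. Thus $H(V,K)$ is the harmonic measure of the new boundary. We set $m_V(e)=0$ for $e\notin\partial V$. For a boundary edge $e$, both $h_V(e)$ and $m_V(e)$ decrease as $V$ shrinks.

Let $\cV$ be the class of domains $V\subset\Lambda_{Mr}$ with $\rho(V)\ge r/M$. The next lemma is proved in Section~\ref{ssrates}.

\begin{lemma}\label{rates}
There are rates $c_V(e)\in\{0,\,h_V(e)/m_V(e)\}$ such that the following hold uniformly in $V\in\cV$ and $e\in\partial V$.
\begin{enumerate}
\item[(R1)] $c_V(e)\le r^{-1/2+2\eps}$, and the edges of rate zero have total harmonic measure $o(1)$.
\item[(R2)] If $c_V(e)>0$, then $c_V(e)\,\phi_V[K_e\text{ surrounds }0]=(1+o(1))h_V(e)$, and for all $\eta>0$,
\[
c_V(e)\,\phi_V[H(V,K_e)]\le(4+o(1))h_V(e),\qquad c_V(e)\,\phi_V[H(V,K_e)\wedge\eta]\le C\eta^{1/4}h_V(e).
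\]
\item[(R3)] $\displaystyle\sum_{f\in\partial V}c_V(f)\,\phi_V\Bigl[1-\frac{h_{V[K_f]}(e)}{h_V(e)}\Bigr]\ge4-o(1)$.
\item[(R4)] $\displaystyle\sum_{f\in\partial V}c_V(f)\,\phi_V\Bigl[\Bigl(\frac{h_{V[K_f]}(e)}{h_V(e)}-\frac{m_{V[K_f]}(e)}{m_V(e)}\Bigr)_+\Bigr]=o(1)$.
\end{enumerate}
\end{lemma}

Set $c_V(e)=0$ if $V\notin\cV$ or $e\notin\partial V$.

\medskip
\emph{The exploration.} Let $\Pi$ be a Poisson process of unit intensity on $\{\text{edges}\}\times(0,\infty)^2$, independent of $\omega$. Start from $V_0=Q$. A point $(e,t,u)\in\Pi$ \emph{rings} if $e\notin\partial Q\setminus I$ and $u\le c_{V_{t-}}(e)$. The cluster $K$ of $x_e$ is then \emph{absorbed}, we put $V_t=V_{t-}[K]$, and the edges of $\partial V_t\setminus\partial V_{t-}$ are \emph{born} at time $t$. The exploration stops at the first time $T$ at which one of the following happens:
\begin{itemize}
\item it absorbs a cluster $K_*$ that surrounds $0$ and meets $\Lambda_r$, which we call \emph{success};
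\item $V_t\notin\cV$;
\item $t$ reaches $t_*=(\log M)^2$.
\end{itemize}

Each absorbed cluster $K$ has a \emph{line} of ancestors $K_1,\dots,K_j=K$. Here $K_i$ is absorbed by a ring $(b_i,t_i,u_i)$, we have $b_1\in I$, and $b_{i+1}$ is born at time $t_i$. We call $j$ the \emph{generation} of $K$. The edge $b_{i+1}$ is closed and joins $K_i$ to $K_{i+1}$. Put $\omega^K=\omega\cup\{b_2,\dots,b_j\}$. Opening an edge between distinct clusters divides the probability by $\sqrt2$, so
\begin{equation}\label{weight}
\phi_U(\omega)=(\sqrt2)^{j-1}\phi_U(\omega^K).
\end{equation}

Call $K$ \emph{regular} if $c_{V_{t_{i+1}-}}(b_{i+1})\le e^\eps c_{V_{t_i}}(b_{i+1})$ for all $i<j$. For a bridge $b$ of $K_i$, let $K_i^b$ be the part of $K_i$ on the same side of $b$ as $x_{b_i}$. For $i<j$ define
\[
\ell_i=\sum_bc_{V_{t_i-}[K_i^b]}(b),
\]
where the sum is over the bridges of $K_i$ that separate $x_{b_i}$ from the endpoint of $b_{i+1}$ in $K_i$. Finally set
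\[
L_K=\sum_{i<j}\ell_i,\qquad Y_K=\alpha t_j+\beta L_K,\qquad\alpha=4e^\eps,\quad\beta=\frac{\sqrt2}{4}e^\eps.
\]
The next lemma says that $Y_K$ bounds the information lost in passing from $\omega$ to $\omega^K$.

\begin{lemma}\label{density}
Let $z$ be any map from configurations to vertices, and let $F\ge0$. For large $r$ and every $j\ge1$,
\[
\EE\sum_K\one\{z(\omega^K)\in K\}\,e^{-Y_K}F(\omega^K)\le e^{-\eps(j-1)/2}\phi_U[F],
\]
where the sum is over the regular absorbed clusters of generation $j$.
\end{lemma}

\begin{proof}
Apply the Mecke formula for Poisson processes to the points $(b_i,t_i,u_i)$, $2\le i\le j$. Then change variables from $\omega$ to $\omega'=\omega^K$, using \eqref{weight}. The left side becomes
\[
(\sqrt2)^{j-1}\,\EE\Bigl[F(\omega')\sum_{b_2,\dots,b_j\in\omega'}\int\one\{\text{admissible}\}\,e^{-Y_K}\prod_{i=2}^jdt_i\,du_i\Bigr],
\]
where now $\omega'\sim\phi_U$ is independent of $\Pi$. A tuple of points is admissible if, in the exploration of $\omega'\setminus\{b_2,\dots,b_j\}$ with these points added to $\Pi$, the cluster $K$ of $z=z(\omega')$ is absorbed, is regular of generation $j$, and has these points as the last $j-1$ rings of its line.

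Fix $(\omega',\Pi)$ and an admissible tuple. Before time $t_i$, none of $K_i,\dots,K_j$ has been absorbed. Up to that time, the exploration therefore agrees with the exploration of $\omega'\setminus\{b_2,\dots,b_i\}$ with only the points of index at most $i$ added. For $i=1$, this shows that $(b_1,t_1)$ is determined by $(\omega',\Pi)$: it is the ring at which the exploration of $\omega'$ absorbs $z$. In general, it shows that $V_{t_i-}$ is determined by the points of index at most $i$.

Fix those points. List in order the bridges $b$ of $\omega'\setminus\{b_2,\dots,b_i\}$ that separate $x_{b_i}$ from $z$. Let $K(b)$ be the cluster of $x_{b_i}$ when $b$ is closed as well. Put $w(b)=c_{V_{t_i-}[K(b)]}(b)$, and let $\ell(b)$ be the sum of $w$ over the bridges listed before $b$. None of this depends on the later points. Admissibility forces $b_{i+1}$ to be on the list, with $K(b_{i+1})=K_i$ and $\ell(b_{i+1})=\ell_i$. It also forces $t_{i+1}>t_i$ and, by regularity, $u_{i+1}\le e^\eps w(b_{i+1})$. So the integral of $e^{-\alpha(t_{i+1}-t_i)-\beta\ell_i}$ over the point of index $i+1$ is at most
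\[
\frac{e^\eps}{\alpha}\sum_bw(b)e^{-\beta\ell(b)}\le\frac{e^{\eps+\beta\max w}}{\alpha\beta}\le\frac{e^{-\eps/2}}{\sqrt2}.
\]
Here we compared the sum with $\int_0^\infty e^{-\beta\ell}d\ell$, and used (R1) and $\alpha\beta=\sqrt2e^{2\eps}$. Integrating out the points from the last to the first proves the lemma.
\end{proof}

\begin{lemma}\label{cost}
Run the exploration on $\omega\sim\phi_Q$. Then
\begin{equation}\label{time}
(h_Q(I)-o(1))\,\EE[T]\le1+\phi_Q[N],
\end{equation}
the probability of success with $K_*$ not regular tends to $0$, and
\begin{equation}\label{length}
\EE[L_{K_*};\text{success}]\le\Theta\Bigl(\frac{16}{\sqrt2}+o(1)\Bigr)\EE[T].
\end{equation}
Here $\Theta=e^{5t_*}$ in general, and $\Theta=1+o(1)$ if $I=\partial Q$.
\end{lemma}

\begin{proof}
The process $(V_t)$ is a Markov chain. The harmonic measure of $\partial Q\setminus I$ decreases in time. By (R1) and (R2), clusters surrounding $0$ are therefore absorbed at rate at least $h_Q(I)-o(1)$. At most $N+1$ of them are absorbed, which gives \eqref{time}.

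The key observation is that the harmonic measure of a family of descendants is almost a supermartingale; compare \cite{NT} for Hastings--Levitov growth. Fix a stopping time $\tau<T$ and $b\in\partial V_\tau$. Let $\mathcal B_t\subset\partial V_t$ consist of $b$, while it remains on the boundary, and of the edges born from clusters with $b$ on their line. Let $X_t$ be its harmonic measure. If $0$ is absorbed, let $X_t$ be the indicator that the ringing edge was in $\mathcal B_{t-}$.

Rings in $\mathcal B_t$ add to $X_t$ at mean rate at most $(4+o(1))X_t$, by (R2). If $I=\partial Q$, the existing edges of $\mathcal B_t$ lose harmonic measure at mean rate at least $(4-o(1))X_t$, by (R3). If $b$ is on the line of $K_*$, then $X_T=1$. By Gr\"onwall's inequality,
\begin{equation}\label{ancestor}
\PP[\text{success, and $b$ is on the line of }K_*\mid\text{the exploration up to }\tau]\le\Theta\,h_{V_\tau}(b).
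\end{equation}

\emph{Regularity.} By \eqref{ancestor}, (R1) and the last bound in (R2), the probability that the line of $K_*$ has an edge born with rate zero is $o(1)$.

Now let $b$ be an edge born at time $t_0$, and write $h_t=h_{V_t}(b)$ and $m_t=m_{V_t}(b)$. Let $\tau$ be the first time at which $b\in\partial V_t$ and $h_t/m_t>e^\eps h_{t_0}/m_{t_0}$. Put
\[
Z_t=(h_t-h_{t_0}m_t/m_{t_0})_+.
\]
A jump that multiplies $h$ by $x\le1$ and $m$ by $y\le1$ raises $Z$ by at most $(x-y)_+h_{t_0}$. So $\EE[Z_{\tau\wedge T}]=o(1)h_{t_0}$ by (R4), conditionally on the exploration up to $t_0$. Since $Z_\tau\ge(1-e^{-\eps})h_\tau$, \eqref{ancestor} shows that the chance that $\tau<T$ and $b$ later joins the line of $K_*$ is $o(1)h_{t_0}$. The sum of $h_{t_0}$ over all edges ever born has mean at most $5t_*$, by (R2). This proves the claim on regularity.

\emph{The length.} Suppose that $e$ rings in the domain $V$ and absorbs $K$. For a bridge $b$ of $K$, let $K^b$ be the part containing $x_e$, and put $V^b=V[K^b]$. The bridge contributes $c_{V^b}(b)$ to $L_{K_*}$ only if the line of $K_*$ uses a newborn edge attached to $K\setminus K^b$. When $b\in\partial V^b$, these edges have total harmonic measure at most $H(V^b,K\setminus K^b)$. By \eqref{ancestor}, the mean contribution of this ring is at most $\Theta$ times
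\[
\phi_V\Bigl[\sum_{b\text{ bridge of }K_e}c_{V^b}(b)\,H(V^b,K_e\setminus K_e^b)\Bigr]
=\frac1{\sqrt2}\,\phi_V\Bigl[\sum_{b\in\partial V'\setminus\partial V}c_{V'}(b)\,\phi_{V'}[H(V',K_b)]\Bigr],
\]
where $V'=V[K_e]$ on the right. The identity is obtained by closing $b$ and conditioning on the new cluster of $x_e$. By (R2), the right side is at most $(4+o(1))\phi_V[H(V,K_e)]/\sqrt2$. Multiply by $c_V(e)$, sum over $e$ using (R2) again, and integrate up to time $T$. This gives \eqref{length}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{transport}]
Let $G$ be the event of success with $K_*$ regular, and on $G$ put $\omega'=\omega^{K_*}$ and $Y=Y_{K_*}$. In case (II), require in addition that $Y\le(\log M)^2$ on $G$.

Let $O$ be the event that some open circuit in $\Lambda_r$ surrounds $\Lambda_{r/M}$ and belongs to a cluster avoiding $\Lambda_{r/M}$. By RSW it has probability at least $1-CM^{-c}$. On $O$, the exploration can stop only by success or at time $t_*$, and $G$ and $Y$ do not depend on the edges of $\Lambda_{r/M}$.

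Suppose first that $\omega\sim\phi_Q$. In case (I), $\phi_Q[N]\le C$ and $h_Q(I)\ge c$, so Lemma~\ref{cost} and Markov's inequality give (a) and (d). In case (II), Lemma~\ref{cost} and \eqref{nesting} give
\[
\limsup\EE[Y_{K_*};\text{success}]\le\Bigl(\alpha+\frac{16\beta}{\sqrt2}\Bigr)\limsup\EE[T]\le8e^\eps\Bigl(\frac1{6\pi}+o(1)\Bigr)\log M,
\]
where $o(1)$ refers to $M\to\infty$. Since $8/(6\pi)=\xi_0$, (a) and (d) follow again. To pass to $\phi_U$, note that the laws of the edges outside $\Lambda_{r/M}$ under $\phi_U$ and $\phi_Q$ are within $CM^{-c}$ in total variation, by the argument for Lemma~\ref{rsw}(iv). So $\PP[G]$ and $\EE[Y;G]$ change by at most $CM^{-c}(\log M)^2$.

For (b), let $z(\omega)$ be the first vertex of the nonnegative horizontal axis that is connected to $I$, or $0$ if there is none. The cluster $K_*$ contains $0$ or a circuit around $0$, and its ancestors lie outside that circuit. So $z(\omega')\in K_*$, and (b) follows by summing Lemma~\ref{density} over $j$. The same lemma shows that the generation $j$ of $K_*$ is tight on $G\cap\{Y\le y\}$, for each $y$.

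For (c), fix an edge $b$ and an endpoint $v$ of $b$. Condition on $\omega$, and on $\Pi$ up to the time when the cluster of $v$ is absorbed. By (R1), the edge $b$ rings afterwards with probability at most $t_*r^{-1/2+2\eps}$. Apply Lemma~\ref{density} with $z\equiv v$ and $F=(\nabla_bg_r)^2$, and sum over $b$, $v$ and the generation. Along the line of $K_*$ this gives
\[
\EE\Bigl[\sum_{i=2}^j\bigl(g_r(\omega^{K_i})-g_r(\omega^{K_{i-1}})\bigr)^2;\ G,\ Y\le y\Bigr]\le Ce^yt_*\,r^{-1/2+2\eps}\cE(g_r)\longrightarrow0.
\]
Since $\omega^{K_1}=\omega$, and since $Y$ and $j$ are tight on $G$, (c) follows.
\end{proof}

\subsection{The rates}\label{ssrates}

\begin{proof}[Proof of Lemma~\ref{rates}]
\emph{Step 1: Choice of the rates.} Call $e\in\partial V$ \emph{good} if
\begin{equation}\label{good}
h(e)\le r^{-1+\eps}\qquad\text{and}\qquad a_e(s,1/2)\ge c_\eps s^{1/2+\eps}\quad\text{for }h(e)\le s\le1/2.
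\end{equation}
Put $c_V(e)=h_V(e)/m_V(e)$ for good edges, and $c_V(e)=0$ otherwise. By Lemma~\ref{rsw}(i) and (iii), $c_V(e)\le Ch(e)^{1/2-\eps}\le r^{-1/2+2\eps}$. To get (R1), we show that for a suitable $c_\eps>0$ the good edges have harmonic measure $1-o(1)$.

Let $\varphi=\psi^{-1}$ and $d(s)=\operatorname{dist}(\varphi((1-s)\zeta_e),\partial\Omega)$. Fix a large $\lambda$. Suppose that $h(e)\le s\le1/(2\lambda)$, and that $d(s)$ is large in terms of $\lambda$. Restrict the model to the image under $\varphi$ of the disk with center $(1-\lambda s)\zeta_e$ and radius $(\lambda-1/2)s$, and wire the part lying in $B_e(s)$. By Koebe distortion these Dobrushin domains, rescaled, form a precompact family. Seen from the center, the wired arc has harmonic measure at least $c/\lambda$. By Proposition~\ref{limits}(a), its cluster surrounds the center with probability at least $c\lambda^{-1/2}$. Monotonicity in the domain and Lemma~\ref{rsw}(i), (ii) then give
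\begin{equation}\label{half}
a_e(s,\lambda s)\ge c\lambda^{-1/2},\qquad\text{with $c$ independent of $\lambda$.}
\end{equation}

Makarov's inequality for Bloch functions \cite[Theorem 8.9]{Pom} gives
\[
\int_{\partial\DD}\Bigl|\log\frac{\varphi'((1-s)\zeta)}{\varphi'(0)}\Bigr|^4|d\zeta|\le C\log^2(2/s).
\]
Fix $\eps'$ much smaller than $\eps$, and take a union bound over dyadic $s$. Outside a set of $\zeta$ of measure $O(1/\log r)$, we get $r^{1-\eps'}\le|\varphi'((1-s)\zeta)|\le r^{1+\eps'}$ for all $s\in[r^{-2},1]$.

Suppose that $\psi(e^*)$ contains such a $\zeta$. By Koebe distortion, $csr^{1-\eps'}\le d(s)\le Csr^{1+\eps'}$ for $s\ge h(e)\vee r^{-2}$. Since $d(s)\ge c$ for $s\ge h(e)$ and $d(h(e))\le C$, it follows that $h(e)=r^{-1+O(\eps')}$. Moreover, \eqref{half} applies for $s\ge r^{-1+2\eps'}$. For $\lambda$ large in terms of $\eps$, Lemma~\ref{rsw}(i) then gives $a_e(s,1/2)\ge cs^{1/2+\eps/2}$ in that range. The remaining scales cost a factor $r^{-O(\eps')}$, so $e$ is good. This proves (R1).

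\emph{Step 2: Small clusters.} For good $f$, let $s(K_f)$ be the smallest dyadic $s\in[h(f),1/2]$ with $K_f\subset B_f(s)$, or $1$ if there is none. By Lemma~\ref{rsw}(i), (iii) and \eqref{good},
\begin{equation}\label{small}
c_V(f)\,\phi_V[s(K_f)=s]\le\frac{Ch(f)}{a_f(s\wedge\frac12,\frac12)}\le Ch(f)s^{-3/4}.
\end{equation}
By \eqref{squares}, both $H(V,K_f)$ and $1-\rho(V[K_f])/\rho(V)$ are at most $Cs(K_f)$. Summing over $s$ gives the last bound in (R2).

\emph{Step 3: Large clusters.} Let $e$ be any edge of $\partial V$, and rotate so that $\zeta_e=1$. Let $D_e\subset\DD$ be the image under $\psi$ of the polygon of $V[K_e]$, or $\varnothing$ if $K_e$ surrounds $0$.

Fix a small $s$. Explore the outer boundary loop of $K_e$, starting at $e$, until the explored part of $K_e$ leaves $B_e(s)$. Let $E_s$ be the event that this happens; otherwise $K_e\subset B_e(Cs)$. On $E_s$ the unexplored part is a Dobrushin domain. Its image is $\DD$ minus a set within distance $Cs$ of $1$, and its wired arc has harmonic measure $\theta/2\pi\le Cs$.

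By RSW, the wired arc reaches a fixed distance from $1$ with conditional probability $O(\theta^c)$, and reaches $0$ with conditional probability $O(\theta^c\rho(V)^{-1/8})$. On the other hand, $m_V(e)\ge cs^C\phi_V[E_s]$. So for fixed $s$, the values $\theta<\theta_0$ contribute a fraction of $m_V(e)$ that vanishes as $\theta_0\to0$. For $\theta\ge\theta_0$, Proposition~\ref{limits}(a) and (b) apply. Letting $r\to\infty$, then $\theta_0\to0$, then $s\to0$, we obtain
\begin{equation}\label{bubble}
m_V(e)\sim\phi_V[S(\theta);E_s]\sim\phi_V[K_e\text{ surrounds }0],\qquad\frac{\phi_V[D_e\in\cdot\,]}{m_V(e)}\longrightarrow\mu,
\end{equation}
uniformly in $V$ and $e$. The last limit holds on the sets where the removed part has diameter bounded below.

Because the interfaces converge as curves, we can couple so that $D_e\to D$ in the Carath\'eodory sense, and so that $\DD\setminus D_e$ eventually lies in any given neighborhood of $\DD\setminus D$. In particular $H(V,K_e)\to H$. With \eqref{small} and Proposition~\ref{four}, this completes (R2).

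Let $\Phi(D,\zeta)$ be the probability that Brownian motion from $0$, conditioned to exit $\DD$ at $\zeta$, leaves $D$ before exiting. It is lower semicontinuous in $(D,\zeta)$, and its average over $\zeta\in\partial\DD$ is $H$. The quantity $1-h_{V[K_f]}(e)/h_V(e)$ is the average of $\Phi(D_f,\cdot)$ over the arc $\psi(e^*)/\zeta_f$. By (R1), the points $\zeta_f$ of the good edges, weighted by $h(f)$, become uniformly distributed on $\partial\DD$. By \eqref{bubble} and Fatou's lemma, the sum in (R3) is at least $\mu[H]-o(1)=4-o(1)$.

\emph{Step 4: Proof of (R4).} Fix $\eta>0$. Write $V'=V[K_f]$, $x=h_{V'}(e)/h_V(e)$ and $y=m_{V'}(e)/m_V(e)$.

Consider first the clusters with $s(K_f)>\eta$. Their total rate is bounded, by \eqref{small}, so it suffices to show that $(x-y)_+\to0$ a.e. in the coupling of Step 3. The rotation $\zeta_f$ is asymptotically uniform. So for a.e. limit, either $\Phi=1$ at the limit of $\zeta_e$, or the limit domain agrees with $\DD$ near that point. In the first case, $x\to0$.

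In the second case, $V'\supset B_e(t)$ for some fixed $t>0$, and $\rho(V')/\rho(V)$ is bounded below. Let $g$ be the normalized conformal map from the image of the polygon of $V'$ onto $\DD$. Then $x=|g'(\zeta_e)|+o(1)$. Apply the first relation of \eqref{bubble} at $e$, in both $V$ and $V'$. By Lemma~\ref{rsw}(iv), the laws of the two explorations have ratio $1+O((s/t)^c)$. For a given explored set, the two values of $\theta$ have ratio tending to $|g'(\zeta_e)|$ as $s\to0$, by the boundary Harnack principle. Since $S(\theta)$ is asymptotic to a multiple of $\theta^{1/2}$, we get $y=x^{1/2}+o(1)\ge x-o(1)$.

Now consider $K=K_f$ with $s=s(K)\le\eta$. We may assume $f\ne e$, since otherwise $x=0$. Put $d=|\zeta_e-\zeta_f|\wedge\frac12$. Let $\langle\cdot\rangle^+$ denote the critical Ising model on $V$ with the spins $\sigma_v$, $v\in K$, set to $+1$. The Griffiths and GHS inequalities \cite{GHS} give
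\[
\phi_V[x_e\lra0]\le\langle\sigma_{x_e}\sigma_0\rangle^+\le\phi_{V\setminus K}[x_e\lra0]+\langle\sigma_{x_e}\rangle^+\langle\sigma_0\rangle^+.
\]
Each magnetization is at most the probability of a connection to $B_f(s)$ when that set is wired. If $d\ge Cs$, Lemma~\ref{rsw} gives
\[
\langle\sigma_{x_e}\rangle^+\le Ca_f(s,d)\,a_e(0,d),\qquad\langle\sigma_0\rangle^+\le Ca_f(s,d)\,a_e(d,\tfrac12)\,\rho(V)^{-1/8}.
\]
Their product is at most $Ca_f(s,d)^2\phi_V[x_e\lra0]$. So in this range
\[
(x-y)_+\le1-y\le Ca_f(s,d)^2+Cs.
\]
For $d<Cs$ we use $(x-y)_+\le1$. By Lemma~\ref{rsw}(i) and \eqref{good}, $a_f(s,d)^2/a_f(s,\frac12)\le C(s/d)^cd^{-3/4}$. Summing over $s\le\eta$ with \eqref{small}, we find that the small clusters contribute at most
\[
C\eta^{1/4}+C\sum_{f\ne e}h(f)\,|\zeta_e-\zeta_f|^{-3/4}\min\Bigl\{1,\frac{\eta}{|\zeta_e-\zeta_f|}\Bigr\}^c.
\]
Since $|\zeta_e-\zeta_f|\ge c\,h(f)$, the sum is bounded by a constant times the corresponding integral over $\partial\DD$. That integral tends to $0$ with $\eta$, which proves (R4).
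\end{proof}

\subsection{Hausdorff dimension}\label{ssdim}

It remains to apply the energy method, as in \cite{SS,MSW}. A set that carries a nonzero measure $\nu$ with $I_\lambda(\nu)=\iint|t-s|^{-\lambda}\,d\nu(s)\,d\nu(t)<\infty$ has Hausdorff dimension at least $\lambda$.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $a\in(2\xi_0,1)$ and $0<\lambda<1-a$. For each $n$, take $\Lambda$ and $F$ from Lemma~\ref{second}. Let $\omega^\Lambda_t\le\omega_t$ be the stationary dynamics in $\Lambda$, and define $\nu_n(dt)=F(\omega^\Lambda_t)\,dt$ on $[0,1]$. Then
\[
\EE[\nu_n([0,1])]\ge\tfrac12,\qquad\EE[\nu_n([0,1])^2]\le\EE[I_\lambda(\nu_n)]\le C\int_0^1t^{-\lambda-a}\,dt\le C.
\]
By the Paley--Zygmund and Markov inequalities, the event that $\nu_n([0,1])\ge1/4$ and $I_\lambda(\nu_n)\le C'$ has probability bounded below, for a large constant $C'$. So with positive probability it occurs for infinitely many $n$. In that case, a subsequential weak limit $\nu$ is nonzero and has finite $\lambda$-energy.

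The measure $\nu_n$ is supported on the closure $\mathcal T_n$ of $\{t\in[0,1]:\Lambda_{2R_1}\lra\partial\Lambda_n\text{ in }\omega_t\}$. These sets decrease, so $\nu$ is supported on $\bigcap_n\mathcal T_n$. Every point of this intersection is exceptional, apart possibly from the countably many update times. Hence the exceptional times have dimension at least $\lambda$ with positive probability.

This dimension is a function of the i.i.d. clocks and update variables attached to the edges, and it is invariant under translations of $\ZZ^2$. By ergodicity it is a.s. constant. Letting $\lambda$ increase to $1-2\xi_0=1-8/(3\pi)$ completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Che} D. Chelkak. Robust discrete complex analysis: a toolbox. \emph{Ann. Probab.} 44 (2016).
\bibitem{CDH} D. Chelkak, H. Duminil-Copin and C. Hongler. Crossing probabilities in topological rectangles for the critical planar FK-Ising model. \emph{Electron. J. Probab.} 21 (2016).
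\bibitem{CDHKS} D. Chelkak, H. Duminil-Copin, C. Hongler, A. Kemppainen and S. Smirnov. Convergence of Ising interfaces to Schramm's SLE curves. \emph{C. R. Math.} 352 (2014).
\bibitem{CHI1} D. Chelkak, C. Hongler and K. Izyurov. Conformal invariance of spin correlations in the planar Ising model. \emph{Ann. of Math.} 181 (2015).
\bibitem{CHI2} D. Chelkak, C. Hongler and K. Izyurov. Correlations of primary fields in the critical Ising model. arXiv:2103.10263.
\bibitem{DPRZ} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni. Thick points for planar Brownian motion and the Erd\H{o}s--Taylor conjecture on random walk. \emph{Acta Math.} 186 (2001).
\bibitem{DGP} H. Duminil-Copin, C. Garban and G. Pete. The near-critical planar FK-Ising model. \emph{Comm. Math. Phys.} 326 (2014).
\bibitem{DHN} H. Duminil-Copin, C. Hongler and P. Nolin. Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model. \emph{Comm. Pure Appl. Math.} 64 (2011).
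\bibitem{GPS} C. Garban, G. Pete and O. Schramm. The Fourier spectrum of critical percolation. \emph{Acta Math.} 205 (2010).
\bibitem{GV} C. Garban and H. Vanneuville. Exceptional times for percolation under exclusion dynamics. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).
\bibitem{GW} C. Garban and H. Wu. On the convergence of FK-Ising percolation to SLE$(16/3,16/3-6)$. \emph{J. Theoret. Probab.} 33 (2020).
\bibitem{GHS} R. Griffiths, C. Hurst and S. Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.} 11 (1970).
\bibitem{Gri} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{HPS} O. H\"aggstr\"om, Y. Peres and J. Steif. Dynamical percolation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997).
\bibitem{Har} T. Harris. A correlation inequality for Markov processes in partially ordered state spaces. \emph{Ann. Probab.} 5 (1977).
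\bibitem{KS1} A. Kemppainen and S. Smirnov. Random curves, scaling limits and Loewner evolutions. \emph{Ann. Probab.} 45 (2017).
\bibitem{KS2} A. Kemppainen and S. Smirnov. Conformal invariance in random cluster models. II. Full scaling limit as a branching SLE. arXiv:1609.08527.
\bibitem{MS} J. Miller and S. Sheffield. Imaginary geometry III: reversibility of SLE$_\kappa$ for $\kappa\in(4,8)$. \emph{Ann. of Math.} 184 (2016).
\bibitem{MSW} J. Miller, N. Sun and D. B. Wilson. The Hausdorff dimension of the CLE gasket. \emph{Ann. Probab.} 42 (2014), 1644--1665.
\bibitem{NT} J. Norris and A. Turner. Hastings--Levitov aggregation in the small-particle limit. \emph{Comm. Math. Phys.} 316 (2012).
\bibitem{Pom} Ch. Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.
\bibitem{SSW} O. Schramm, S. Sheffield and D. B. Wilson. Conformal radii for conformal loop ensembles. \emph{Comm. Math. Phys.} 288 (2009).
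\bibitem{SS} O. Schramm and J. Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.} 171 (2010).
\bibitem{SW} O. Schramm and D. B. Wilson. SLE coordinate changes. \emph{New York J. Math.} 11 (2005).
\bibitem{Smi} S. Smirnov. Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model. \emph{Ann. of Math.} 172 (2010).
\bibitem{TV1} V. Tassion and H. Vanneuville. Noise sensitivity of percolation via differential inequalities. \emph{Proc. Lond. Math. Soc.} 126 (2023).
\bibitem{TV2} V. Tassion and H. Vanneuville. Noise sensitivity of crossings for high temperature Ising model. arXiv:2505.11457.
\bibitem{WW} W. Werner and H. Wu. On conformally invariant CLE explorations. \emph{Comm. Math. Phys.} 320 (2013).
\end{thebibliography}

\end{document}
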